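# Polynomials, the Borsuk–Ulam theorem and Weyl laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Weyl law, and hence of the smooth closing lemma, for Hamiltonian diffeomorphisms of the 2-sphere. The spectral invariants are defined from a Cauchy–Riemann equation for the coefficients of a polynomial, whose solutions are supplied by the Borsuk–Ulam theorem. The proof uses no Floer homology and no counting or compactness theory of holomorphic curves. We also prove directly, in any dimension, the criterion of Mak, Seyfaddini and Smith which derives a Weyl law from idempotents of symmetric products.

## 1. Introduction

### 1.1 Overview

Let $(M,\omega)$ be a closed connected symplectic manifold. The smooth closing lemma for $M$ asserts that every Hamiltonian diffeomorphism acquires a periodic point in any given non-empty open set after a $C^\infty$-small Hamiltonian perturbation.

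Mak, Seyfaddini and Smith [MSS1] show that a Weyl law, and with it the closing lemma, holds when the orbifold quantum cohomologies of the spaces $\mathrm{Sym}^k(M)$ contain suitable idempotents. They find such idempotents for $M=S^2$, using orbifold Hamiltonian Floer theory [MSS2], orbifold Lagrangian Floer theory [CP], and an assumption on open-closed maps.

We reprove their two main results.

1. On $S^2$ we construct spectral invariants with all the formal properties listed in [MSS1, §1.3], and prove the Weyl law and the closing lemma. This is unconditional and uses only classical theorems.
2. On any $M$ we prove the idempotent criterion, without Banyaga's theorem that $\widetilde{\mathrm{Ham}}(M)$ is perfect.

The idea for the sphere is to treat $k$ points of $S^2$ as the roots of a polynomial $P$. Floer's equation for the roots becomes an equation $\bar\partial P=N(z,P)$, with $N$ continuous and odd in $P$. The Borsuk–Ulam theorem solves it under almost as many linear constraints as a dimension count allows in the linear case. The action is the flux of an essentially subharmonic function $\log\|P\|$, and the Weyl law follows by forcing $P$ to vanish to high order at the centres of small balls.

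The closing lemma on $S^2$ is due to Asaoka and Irie [AI]. Weyl laws on surfaces were proved with periodic Floer homology in [CPZ, EH] and with Lagrangian links in [CGHMSS]. The closest earlier work, and the most elementary proof we know of, is Edtmair's [Ed]; see also the survey [Hu2]. It covers all closed surfaces and avoids Floer homology. On the sphere it still needs the non-vanishing of Gromov–Taubes invariants of $S^2\times S^2$, neck stretching with Taubes' compactness theorem, the relative adjunction formula and the writhe bound. None of these is needed here.

### 1.2 Symmetric products and Weyl laws

Our conventions are
$$\omega(X_H,\cdot)=-dH,\qquad (H\#G)_t=H_t+G_t\circ(\varphi_H^t)^{-1},\qquad \bar H_t=-H_t\circ\varphi^t_H .$$
We write $\mathrm{av}(H)$ for the average of $H$ over $[0,1]\times M$.

A *$k$-loop* is a $k$-tuple of smooth paths $x_i:[0,1]\to M$ with $x_i(1)=x_{\sigma(i)}(0)$ for some permutation $\sigma$. If the cycle $\sum x_i$ bounds a chain $C$, we call
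$$\sum_i\int_0^1H_t(x_i(t))\,dt-\int_C\omega$$
an *action* of the $k$-loop. A *$k$-orbit* is a $k$-loop made of trajectories of $X_H$. The set of all actions of $k$-orbits is $\mathrm{Spec}_k(H)$.

**Theorem 1.1.** *Give $S^2$ area $1$. There are functions $c_k:C^\infty([0,1]\times S^2)\to\mathbb R$, $k\ge1$, with $c_k(0)=0$ and the following properties.*

1. *(Symplectic invariance) $c_k(H\circ\psi)=c_k(H)$ for every symplectomorphism $\psi$.*
2. *(Spectrality) $c_k(H)\in\mathrm{Spec}_k(H)$.*
3. *(Hofer Lipschitz) $c_k(H)-c_k(G)\le k\int_0^1\max(H_t-G_t)\,dt$.*
4. *(Monotonicity) $H\le G$ implies $c_k(H)\le c_k(G)$.*
5. *(Homotopy invariance) On mean-normalized Hamiltonians, $c_k$ depends only on the class in $\widetilde{\mathrm{Ham}}$.*
6. *(Shift) $c_k(H+f(t))=c_k(H)+k\int_0^1f\,dt$.*
7. *(Subadditivity) $c_k(H\#G)\le c_k(H)+c_k(G)$.*

*Moreover they satisfy the Weyl law: for every $H$,*
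$$\lim_{k\to\infty}\tfrac1k\,c_k(H)=\mathrm{av}(H).$$

Items 4 and 6 follow from item 3. We do not claim that these $c_k$ coincide with the orbifold invariants of [MSS1].

**Corollary 1.2.** *Let $\psi$ be a diffeomorphism of $S^2$ preserving $\omega$, and let $G\ge0$ be a non-zero Hamiltonian. For some $s\in[0,1]$, the map $\varphi_G^s\circ\psi$ has a periodic orbit meeting the support of $G$. In particular the smooth closing lemma holds on $S^2$.*

Here the support of $G$ means the closure of $\bigcup_t\{G_t\ne0\}$.

### 1.3 Sufficient conditions for Weyl laws

**Theorem 1.3.** *Let $c_k:C^\infty([0,1]\times M)\to\mathbb R$ satisfy items 1, 3, 5 and 7 above. If $c_k(H)+c_k(\bar H)=o(k)$ for each $H$, then the $c_k$ satisfy the Weyl law.*

**Corollary 1.4** (the criterion of [MSS1, §1.4]). *Let $A_k$ be a bulk-deformed orbifold quantum cohomology of $\mathrm{Sym}^k(M)$, over the Novikov field $\Lambda$. Let $e_k\in A_k$ be non-zero idempotents with $e_kA_k=\Lambda e_k$ and $\mathrm{val}(e_k)/k\to0$. Then the invariants $H\mapsto c(e_k,\mathrm{Sym}^kH)$ satisfy the Weyl law, and the smooth closing lemma holds on $M$.*

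Corollary 1.4 is a statement about the invariants of [MSS2]. As in [MSS1], their formal properties are its input; we list them in §2.2. Theorem 1.1 is independent of that theory. We do not revisit the results of [MSS1] on Lagrangian links.

**Remark 1.5.** Several ideas below are borrowed.

- Defining an invariant by a min-max over all auxiliary data is due to McDuff–Siegel [MSi], Hutchings [Hu1] and Edtmair [Ed]. Ball packings give the Weyl laws of [EH, Ed].
- Encoding a pseudoholomorphic multisection by symmetric functions, at the price of a non-smooth equation, appears in Donaldson–Smith [DS] and Siebert–Tian [SiT].
- Homogeneous lifts of Hamiltonians on projective space go back to Fortune [Fo], and curvature estimates for spectral invariants to Schwarz [Sc] and Entov [En].
- Sukhov and Tumanov [SuT] replace Gromov compactness by the Schauder theorem in their proof of non-squeezing.
- The linearity step in §2.2 is a simple case of an argument of Entov–Polterovich–Zapolsky [EPZ].

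### 1.4 Structure of the paper

Section 2 contains the formal arguments, valid on any $M$. Section 3 studies the equation for polynomials. Section 4 proves Theorem 1.1.

## 2. Weyl laws, idempotents and periodic orbits

### 2.1 Weyl laws and closing lemmas

*We recall Irie's argument [Ir] that a Weyl law produces periodic orbits.*

**Lemma 2.1.** *The set $\mathrm{Spec}_k(H)$ has measure zero.*

*Proof.* Fix a $k$-orbit, its permutation $\sigma$, and a bounding chain. For $y\in M^k$ near its initial point, follow the trajectory from each $y_i$, and join its end to $y_{\sigma(i)}$ by a short geodesic. Integrate $H$ along the trajectories and subtract the area of the correspondingly deformed chain. This gives a smooth function of $y$.

Since $dH(\xi)=\omega(\xi,X_H)$, only the geodesics contribute to its derivative. So $y$ is a critical point whenever the geodesics are constant. Countably many such functions account for all actions of $k$-orbits, and Sard's theorem applies. ∎

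**Lemma 2.2.** *Suppose that the $c_k$ are continuous, satisfy the Weyl law, and have $c_k(H)\in\mathrm{Spec}_k(H)+\Pi_k$ for countable groups $\Pi_k\subset\mathbb R$. Then the conclusions of Corollary 1.2 hold for all $\psi\in\mathrm{Ham}(M)$.*

*Proof.* Write $\psi=\varphi^1_H$. By reparametrizing time and concatenating, form a smooth family $H^s$ which first runs $H$ for time $1$ and then $G$ for time $s$.

Suppose that no periodic orbit of any $\varphi_G^s\circ\psi$ meets the support of $G$. Then every $k$-orbit of $H^s$ rests outside that support during the second stage, so $\mathrm{Spec}_k(H^s)\subset\mathrm{Spec}_k(H^0)$. The continuous function $s\mapsto c_k(H^s)$ takes values in a null set, so it is constant. The Weyl law now contradicts $\mathrm{av}(H^1)-\mathrm{av}(H^0)=\mathrm{av}(G)>0$.

For the closing lemma, take $G$ to be $C^\infty$-small and supported in the given open set. ∎

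By the theorems of Smale and Moser, every symplectomorphism of $S^2$ is Hamiltonian. Hence Theorem 1.1 implies Corollary 1.2.

### 2.2 Idempotents and invariant measures

*We show that any limit of the $c_k/k$ is integration against an invariant measure.*

*Proof of Theorem 1.3.* The functions $c_k/k$ are $1$-Lipschitz for the uniform norm on a separable space, and $c_k(0)/k\to0$. So every subsequence has a further subsequence converging pointwise. It suffices to show that any such limit $c$ equals $\mathrm{av}$.

The limit inherits items 1, 3, 5 and 7, with $k=1$, and satisfies $c(\bar G)=-c(G)$. Since $(H\#G)\#\bar G=H$, subadditivity gives $c(H)\le c(H\#G)-c(G)$. Hence
$$c(H\#G)=c(H)+c(G).$$

Let $F,G$ be autonomous. From $aF\#bF=(a+b)F$ and continuity we get $c(aF)=a\,c(F)$ for $a\in\mathbb R$. Since $\varepsilon F\#\varepsilon G=\varepsilon(F+G)+O(\varepsilon^2)$ uniformly, it follows that $c(F+G)=c(F)+c(G)$.

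Thus $c$ is a monotone linear functional on $C^\infty(M)$ with $c(1)=1$, that is, a probability measure. By item 1 this measure is locally translation invariant in Darboux charts. As $M$ is connected, it is the normalized volume.

For time-dependent $H$, we may shift so that $H$ is mean-normalized. Put $H^j_t=\frac1pH_{(j-1+t)/p}$ for $1\le j\le p$. Then $H^p\#\cdots\#H^1$ has the same class as $H$, so $c(H)=\sum_jc(H^j)$. Each $H^j$ is within $O(p^{-2})$ of an autonomous function of mean zero. Hence $c(H)=O(1/p)$ for all $p$, and $c(H)=0$. ∎

*Proof of Corollary 1.4.* Write $c(a,H)$ for $c(a,\mathrm{Sym}^kH)$. The Floer-theoretic input consists of items 1, 3 and 5, spectrality as in Lemma 2.2, and the formulas
$$c(ab,H\#G)\le c(a,H)+c(b,G),\qquad c(\lambda a,H)=c(a,H)-\mathrm{val}\,\lambda,\qquad c(a,0)=-\mathrm{val}\,a,$$
$$c(a,\bar H)=-\inf\{c(b,H):\mathrm{val}\langle a,b\rangle\le0\}.$$
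The last is Poincaré duality, which [MSS1] uses through [PR, Theorem 12.6.1]. The following estimate is that of Entov–Polterovich [EP].

Let $e=e_k$, and suppose $\mathrm{val}\langle e,b\rangle\le0$. Write $eb=\lambda e$. Then $\langle e,b\rangle=\lambda\langle e,1\rangle$, so $\mathrm{val}\,\lambda\le-\mathrm{val}\,e$. Therefore
$$c(b,H)\ge c(eb,H)-c(e,0)\ge c(e,H)+2\,\mathrm{val}\,e .$$
Duality and subadditivity give $0\le c(e,H)+c(e,\bar H)\le-2\,\mathrm{val}\,e$. Now apply Theorem 1.3 and Lemma 2.2. ∎

## 3. Floer's equation for polynomials

### 3.1 Classical input

Put $d^cf=-\frac1{2\pi}df\circ i$, so that $dd^c\log|z|=\delta_0$. Let $\mathbb D$ be the open unit disc, and fix $p>2$. Besides elliptic regularity and Vitali's covering theorem, we use the following.

**(a) Cauchy transform.** For $f\in L^p(\mathbb C)$ supported in a fixed disc, $Tf=\frac1{\pi z}*f$ lies in $W^{1,p}_{loc}$, solves $\bar\partial Tf=f$, and tends to $0$ at infinity. The operator $T$ is compact into the continuous functions on any closed disc.

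**(b) Borsuk–Ulam** [De, §8]. Let $\Phi$ be an odd continuous self-map of a Banach space, with $\Phi-\mathrm{id}$ compact on bounded sets. If its image lies in a proper closed subspace, then $\Phi$ has a zero on the unit sphere.

**(c) Carleman** [McS, Theorem 2.3.5]. Let $f\in W^{1,p}_{loc}$ be a vector-valued function on a connected planar domain. If $|\bar\partial f|\le C|f|$ a.e., with $C$ locally bounded, then $f\equiv0$ or its zeros are isolated.

**(d) Removable singularities** [Ra, Theorem 3.6.1]. A bounded-above subharmonic function on a punctured disc extends subharmonically over the puncture.

**(e) Lelong** [Ch, §15]. An effective divisor in a ball of radius $r$ in $\mathbb C^2$, with multiplicity $m$ at the centre, has area at least $m\pi r^2$.

### 3.2 The equation

*We lift Floer's equation from $S^2$ to $\mathbb C^2$, and extend it to polynomials by the Leibniz rule.*

By Moser's theorem we may take $S^2=\mathbb{CP}^1=\mathbb C\cup\{\infty\}$ with the Fubini–Study form. Its pull-back to $\mathbb C^2\setminus0$ is $d\alpha$, where $\alpha=d^c\log|v|$.

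For $F\in C^\infty(S^2)$, let $Y_F$ be the lift of $X_F$ to $\mathbb C^2\setminus0$ which is tangent to the spheres $|v|=\text{const}$ and has $\alpha(Y_F)=F$. Then $Y_F(\lambda v)=\lambda Y_F(v)$ for $\lambda\in\mathbb C^*$.

A *connection* on a planar domain is a smooth $1$-form $K$ with values in $C^\infty(S^2)$. In a holomorphic coordinate $s+it$, write $K=F\,ds+G\,dt$ and put
$$R=\big(\partial_sG-\partial_tF+\omega(X_F,X_G)\big)\,ds\wedge dt,\qquad N(z,v)=\tfrac12(Y_F+iY_G)(v).$$
The *curvature* $R$, and the equation $\bar\partial v=N(z,v)$, do not depend on the coordinate.

Let $v$ be a smooth nowhere-zero solution of this equation. Then $u=[v]$ solves Floer's equation $\partial_tu-X_G=i(\partial_su-X_F)$. Write $E(u)=|\partial_su-X_F|^2\,ds\wedge dt$. We claim that
$$d^c\log|v|=v^*\alpha-K(u),\qquad dd^c\log|v|=E(u)-R(u).\tag{3.1}$$
The equation says that $dv-Y_K$ is complex linear. Applying $\alpha$ to it gives the first identity, since $Y_K$ annihilates $\log|v|$. For the second, differentiate the first and use
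$$\omega(u_s-X_F,u_t-X_G)=\omega(u_s,u_t)-dG(u_s)+dF(u_t)+\omega(X_F,X_G).$$

Regard $v=(v^0,v^1)$ as the polynomial $v(x)=v^0x-v^1$, with root $[v]\in S^2$. Let $\mathcal P_k$ be the $(k+1)$-dimensional space of polynomials in $x$ of degree at most $k$. A non-zero $P\in\mathcal P_k$ factors as $v_1\cdots v_k$, uniquely up to order and up to scalars with product $1$. So we may define
$$\|P\|=\prod_i|v_i|,\qquad N(z,P)=\sum_iv_1\cdots N(z,v_i)\cdots v_k,$$
and set both to zero at $P=0$.

Both are continuous, because factors of equal length subconverge when $P$ converges. By homogeneity $\|P\|$ is comparable to a norm, and $N(z,\lambda P)=\lambda N(z,P)$.

A *solution* on a connected domain is a continuous map $P\not\equiv0$ into $\mathcal P_k$ satisfying
$$\bar\partial P=N(z,P)$$
in the sense of distributions. By (a), solutions lie in $W^{1,p}_{loc}$.

### 3.3 Subharmonicity

*Collisions of roots and zeros of $P$ are isolated, and contribute with a favourable sign.*

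**Proposition 3.1.** *Let $P$ be a solution. Outside a closed discrete set $Z$, it is locally a product $v_1\cdots v_k$ of smooth nowhere-zero solutions of $\bar\partial v=N(z,v)$. The distribution $\mu_P=dd^c\log\|P\|$ is a measure, non-negative on $Z$, and with $u_i=[v_i]$,*
$$\mu_P=\sum_i\big(E(u_i)-R(u_i)\big)\quad\text{outside }Z.\tag{3.2}$$

*Proof.* Let $r$ be the largest number of distinct roots in $S^2$ of a non-zero value $P(z)$. Let $W$ be the open set where it is attained, and $Z$ its complement.

*Step 1: factorization on $W$.* Locally on $W$ the distinct roots vary continuously, with constant multiplicities $m_j$. After a rotation of $S^2$ they are finite. The $j$-th is then a simple root of $\partial_x^{m_j-1}P$, so it is of class $W^{1,p}$ by the implicit function theorem. Hence $P=\prod_jw_j^{m_j}$ locally, with $w_j\in W^{1,p}$.

Dividing the equation by $P$ gives, almost everywhere,
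$$\sum_jm_j\,\frac{\bar\partial w_j-N(z,w_j)}{w_j}=0$$
as rational functions of $x$. The possible poles are distinct, so each quotient is a constant $g_j(z)$. Here $g_j\in L^p$ and $\sum m_jg_j=0$.

On a small disc, replace $w_j$ by $e^{-Tg_j}w_j$. The product is unchanged, and now $\bar\partial w_j=N(z,w_j)$. The $w_j$ are smooth by elliptic regularity. Formula (3.2) follows from (3.1).

*Step 2: $Z$ is discrete.* For $P=v_1\cdots v_k$ put
$$\Delta=P\sum_{|S|=r}\ \prod_{i,j\in S,\ i\ne j}\det(v_i,v_j)\prod_{l\notin S}v_l^{\,2r-2},$$
where $S$ runs over subsets of $\{1,\dots,k\}$. This expression is symmetric in the $v_i$ and homogeneous of the same degree in each. It is therefore a polynomial map of the coefficients of $P$, with values in a space of polynomials in $x$. In particular $\Delta(z)$ lies in $W^{1,p}_{loc}$.

It vanishes on $Z$. On $W$, use the factors from Step 1. The non-zero summands are then all equal, so $\Delta$ is a non-zero constant times a product of terms $w_j$ and $\det(w_i,w_j)$ with $i\neq j$.

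Each such term $f$ satisfies $|\bar\partial f|\le C|f|$, with $C$ locally bounded on the whole domain. For $w_j$ this is the equation. For the determinants, the function
$$\det(N(z,v),w)+\det(v,N(z,w))$$
is smooth, homogeneous of degree one in each of $v$ and $w$, and zero when $[v]=[w]$. Since $|\det(v,w)|/(|v||w|)$ is comparable to the distance from $[v]$ to $[w]$, this function is at most $C|\det(v,w)|$ in modulus.

Thus $|\bar\partial\Delta|\le C|\Delta|$ on $W$. The same holds a.e. on $Z$, because a Sobolev function has zero derivative a.e. on its zero set. By (c), $Z$ is discrete.

*Step 3: the points of $Z$.* Near such a point, (3.2) shows that $\log\|P\|+C|z|^2$ is subharmonic on a punctured disc for large $C$. It is bounded above, so by (d) it is subharmonic on the whole disc. ∎

### 3.4 Existence

*We solve the equation under linear constraints.*

A *linear condition* is the vanishing of a complex linear functional on $C^0(\mathbb D,\mathcal P_k)$ which is continuous for locally uniform convergence.

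**Proposition 3.2.** *Let $K$ be a connection with compact support in $\mathbb D$, and let $n\ge0$ be an integer. Given at most $(k+1)n$ linear conditions, there is a solution on $\mathbb D$ which satisfies them and has $\mu_P(\mathbb D)\le n$.*

*Proof.* Let $\mathcal Q$ be the space of polynomials in $z$ of degree at most $n$ with coefficients in $\mathcal P_k$. It has dimension $(k+1)(n+1)$. So we may write the conditions as $\ell(P)=0$, where $\ell$ takes values in a proper subspace of $\mathcal Q$. The self-map
$$\Phi(P,Q)=\big(P-Q-TN(\cdot,P),\ \ell(P)\big)$$
of $C^0(\overline{\mathbb D},\mathcal P_k)\oplus\mathcal Q$ satisfies the hypotheses of (b). It therefore has a zero $(P,Q)\ne0$. Here $P\not\equiv0$, since otherwise $Q=0$ too.

The formula $P=Q+TN(\cdot,P)$ extends $P$ to a solution on $\mathbb C$, with $\log\|P\|\le n\log|z|+O(1)$ at infinity. Outside $\mathbb D$ we have $R=0$, so $\mu_P\ge0$ there. By Jensen's formula, the mean of $\log\|P\|$ on the circle of radius $r\geq 1$ is at least $\mu_P(\mathbb D)\log r-O(1)$. Hence $\mu_P(\mathbb D)\le n$. ∎

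## 4. Spectral invariants on the sphere

### 4.1 Definition and formal properties

*We define $c_k$, and derive its formal properties from one inequality.*

Fix a smooth non-decreasing $\tau:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Replacing $H_t$ by $\tau'(t)H_{\tau(t)}$ respects $\#$. It preserves the spectrum, the class in $\widetilde{\mathrm{Ham}}$, and the integrals in Theorem 1.1. So it suffices to treat Hamiltonians which vanish for $t$ near $0$ and $1$, and from now on we do so.

On $\mathbb C^*$ we use the coordinates $z=e^{2\pi(s+it)}$. Let $\beta(s)$ denote a smooth non-decreasing function, equal to $0$ for $s\ll0$ and to $1$ near $s=0$.

**Definition 4.1.** A *filling* of $H$ consists of a connection on $\mathbb D$ equal to $H_t\,dt$ near the boundary, an integer $n\ge0$, and at most $(k+1)n$ linear conditions. Its *value* is
$$\sup_P\big(n-\mu_P(\mathbb D)\big),$$
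taken over the solutions on $\mathbb D$ which satisfy the conditions. We define $c_k(H)$ to be the infimum of the values of all fillings of $H$.

No boundary condition is imposed on $P$. By Proposition 3.1, $\mu_P(\mathbb D)$ is well defined in $(-\infty,+\infty]$. Proposition 3.2 shows that $c_k(0)\ge0$.

**Lemma 4.2.** *Let $\mathbb D_1,\dots,\mathbb D_q$, $q\ge0$, be round open discs with disjoint closures in $\mathbb D$, each identified with $\mathbb D$ by a translation and a dilation. Let $K$ be a connection on $\Sigma=\mathbb D\setminus\bigcup\mathbb D_j$, equal to $H_t\,dt$ near $\partial\mathbb D$ and to $H^j_t\,dt$ near $\partial\mathbb D_j$. Then*
$$c_k(H)\le\sum_jc_k(H^j)+k\int_\Sigma\max_{S^2}R.$$

*Proof.* Insert fillings of the $H^j$ into the discs, add their integers, and impose all their conditions. This gives a filling of $H$. A solution for it has isolated zeros, so it restricts to a solution on each $\mathbb D_j$. By Proposition 3.1,
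$$\mu_P(\mathbb D)\ge\sum_j\mu_P(\mathbb D_j)-k\int_\Sigma\max_{S^2} R.$$
Take the supremum over $P$, and then the infimum over the inserted fillings. ∎

*Finiteness and items 3, 4, 6.* With $q=0$ and $K=\beta H\,dt$, the lemma gives $c_k(H)\le k\int\max H_t\,dt$. In particular $c_k(0)=0$. With $q=1$ and $K=((1-\beta)G+\beta H)\,dt$, it gives
$$c_k(H)\le c_k(G)+k\int_0^1\max(H_t-G_t)\,dt.$$
Taking $H=0$ shows that $c_k(G)>-\infty$. So $c_k$ is finite and these items hold.

*Item 5.* Let $\Psi(s,t)$ be a homotopy, rel endpoints, between the flows of two mean-normalized Hamiltonians. Choose it independent of $s$ near the ends of the $s$-interval, and of $t$ near $t=0,1$. Let $F$ and $G$ be the mean-normalized generators of $\partial_s\Psi$ and $\partial_t\Psi$. Then $K=F\,ds+G\,dt$ is a connection on an annulus.

Equality of mixed partial derivatives of $\Psi$ says that the coefficient of $R$ has zero Hamiltonian vector field. It also has mean zero, so $R=0$. Lemma 4.2 gives one inequality, and symmetry gives the other.

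*Item 7.* Place $\mathbb D_1$ in the upper half of $\mathbb D$ and $\mathbb D_2$ in the lower half. On the $j$-th half, with $\mathbb D_j$ removed, choose a smooth map $\theta_j$ to $\mathbb R/\mathbb Z$ as follows:

- near $\partial\mathbb D_j$ it is the angular coordinate of $\mathbb D_j$;
- near the real axis it is zero;
- near the outer semicircle it depends only on $t$, and increases once around $\mathbb R/\mathbb Z$.

Such a map exists because the prescribed degrees on the two boundary curves agree.

The connection given by $H^j_{\theta_j}\,d\theta_j$ on the $j$-th half has $R=0$. Near $\partial\mathbb D$ it is $H_t\,dt$, where $H$ is a concatenation of $H^1$ and $H^2$. So $c_k(H)\le c_k(H^1)+c_k(H^2)$. Finally, $H$ and $H^2\#H^1$ have the same class and the same average, so items 5 and 6 give $c_k(H)=c_k(H^2\#H^1)$.

### 4.2 Spectrality

*If $c_k(H)$ were not an action, attaching a cylinder would improve a nearly optimal filling.*

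Suppose that $c=c_k(H)\notin\mathrm{Spec}_k(H)$. Then there is $\delta>0$ such that every $k$-loop having an action within $\delta$ of $c$ satisfies
$$\sum_i\int_0^1|\dot x_i-X_H(x_i)|^2\,dt\ge\delta.\tag{4.1}$$
Otherwise we get a sequence of $k$-loops, bounded in $W^{1,2}$, along which this integral tends to $0$ and the actions tend to $c$. A subsequence converges uniformly to a $k$-orbit. The lengths are bounded, so the thin cylinders joining these loops to the limit have area tending to zero. The limit thus has action $c$, a contradiction.

Take a filling of value less than $c+\delta$. Extend its connection by $H_t\,dt$ to the larger disc $\{s<3\}$. After rescaling, this is again a filling of $H$, so its value is at least $c$. Hence it has a solution $P$ for which the function
$$a(s)=n-\mu_P\big(\{|z|<e^{2\pi s}\}\big)$$
satisfies $a(3)>c-\delta$. Also $a(0)<c+\delta$, by the choice of the filling. Since $R=0$ for $s\ge0$, the function $a$ is non-increasing on $[0,3]$. It therefore stays within $\delta$ of $c$.

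Let $s\in(0,3)$ be such that the corresponding circle misses $Z$. The roots $u_i(s,\cdot)$ form a $k$-loop, and we claim that $a(s)$ is one of its actions. By Stokes' theorem and (3.1),
$$a(s)=n+\sum_i\int H_t(u_i)\,dt-\int\sum_iv_i^*\alpha ,$$
where the integrals are over that circle.

The form $\sum v_i^*\alpha$ is the same for every smooth factorization of $P$. Lift the $k$-loop to a $k$-loop $(w_i)$ in $\mathbb C^2\setminus0$. Then $P=\lambda w_1\cdots w_k$ for a loop $\lambda$ in $\mathbb C^*$, and
$$\int\sum_i v_i^*\alpha=\sum_i\int w_i^*\alpha+\deg\lambda.$$
The sum on the right is the area of a chain bounded by the $k$-loop of roots, by Stokes' theorem in $\mathbb C^2\setminus0$. Adding an integer to an action gives another action, so the claim follows.

Now (3.2) and (4.1) give
$$2\delta>a(0)-a(3)\ge\int_0^3\!\!\int_0^1\sum_i|\partial_tu_i-X_H(u_i)|^2\,dt\,ds\ge3\delta.$$
This contradiction proves item 2.

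For item 1, join $\psi$ to the identity through symplectomorphisms $\psi_s$. The continuous function $s\mapsto c_k(H\circ\psi_s)$ takes values in the null set $\mathrm{Spec}_k(H)$, so it is constant.

### 4.3 The Weyl law on $S^2$

*We construct a filling whose conditions force every solution to have large area in a packing by balls.*

It suffices to prove that, for every $H$,
$$\limsup_k\tfrac1k\,c_k(H)\le\mathrm{av}(H).\tag{4.2}$$
Indeed $c_k(H)\ge-c_k(\bar H)$ by subadditivity, and $\mathrm{av}(\bar H)=-\mathrm{av}(H)$. After a shift we may assume that $H\le0$. Fix $\varepsilon\in(0,1)$.

**The balls.** Write $\omega=\rho\,dA$ on $\mathbb C\subset S^2$. Using a lower Riemann sum, choose finitely many open boxes $I_j\times D_j$ with disjoint compact closures in $(0,1)\times\mathbb C$, and constants $h_j,\rho_j>0$. We require that $-H>h_j$ and $\rho\ge\rho_j$ on the closure of the $j$-th box, and that
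$$\sum_jh_j\rho_j\,|I_j|\,|D_j|>-\mathrm{av}(H)-\varepsilon .$$
Choose a Hamiltonian $G$ with $0\le G\le-H$ and $G=h_j$ on the $j$-th box. Choose $\beta$ with $\beta'=1$ on an open interval $J$ of length $1-\varepsilon$.

Give $J\times I_j\times D_j$, with complex coordinates $(s+it,x)$, the flat Kähler form
$$\Omega=h_j\,ds\wedge dt+\rho_j\,dA.$$
By Vitali's theorem these four-dimensional boxes contain disjoint closed round balls $B_1,\dots,B_L$ of total volume
$$V>(1-\varepsilon)(-\mathrm{av}(H)-\varepsilon).$$
Let $(z_l,x_l)$ be the centre of $B_l$. After small translations, the $z_l$ are distinct. Let $a_l$ be $\pi$ times the squared radius of $B_l$, so that $V=\sum a_l^2/2$. We have $a_l\le1$, since $S^2$ has area $1$.

**The filling.** Choose a smooth $\chi:[0,1]\to[0,1]$ which vanishes near the $t$-coordinates of the centres and satisfies $\max G\cdot\int(1-\chi)\,dt<\varepsilon$. Put
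$$K=-\beta(s)\chi(t)G_t\,dt.$$
None of these choices depends on $k$.

Since $K=0$ near $z_l$, solutions are holomorphic there. We require the function $P(z)(x)$ to vanish to order at least $d_l=\lfloor ka_l\rfloor$ at $(z_l,x_l)$. By Cauchy's formula these are linear conditions. Their number is
$$\sum_l\frac{d_l(d_l+1)}2\le k^2V+kL\le(k+1)n,\qquad\text{where } n=\lceil kV\rceil+L.$$
So we have a filling of $-\chi G$. Let $P$ be any solution satisfying its conditions.

**The roots form a complex curve in each box.** On $J\times I_j\times D_j$ the connection is independent of $x$. So the $u_i$ are holomorphic there, and $N(z,v)$ is a bounded multiple of $v$ when $[v]\in D_j$. For $z\notin Z$ we have
$$\bar\partial_zP(z)(x)=g(z,x)\,P(z)(x),\qquad g=\sum_i\frac{N(z,v_i)(x)}{v_i(x)} .$$
A term with $[v_i]\in D_j$ is constant in $x$, and the other terms have no pole in $D_j$. Hence $g$ is holomorphic in $x\in D_j$, and bounded uniformly in $z$ on compact subsets of $D_j$.

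Let $\gamma$ be the Cauchy transform of $g$ in the variable $s+it\in J\times I_j$. Then $e^{-\gamma}P(z)(x)$ is continuous and separately holomorphic, hence holomorphic. Let $C$ be its divisor with the vertical components $\{z\}\times D_j$ removed. Up to a set of area zero, $C$ consists of the graphs of the $u_i$, counted with multiplicity.

**The estimate.** Let $\nu_l$ be the order of vanishing at $z_l$ of the vector-valued holomorphic function $P$. Then $\mu_P(\{z_l\})=\nu_l$, and $C$ has multiplicity at least $d_l-\nu_l$ at the centre of $B_l$. By (e), and since $a_l\le1$,
$$\int_{C\cap B_l}\Omega+\nu_l\ge a_ld_l.\tag{4.3}$$

On the other hand, $R=-\beta'\chi G\,ds\wedge dt$. Replacing $\chi$ by $1$ changes the integral of (3.2) by at most $k\varepsilon$. Thus
$$\mu_P(\mathbb D)\ge\int_{\mathbb D\setminus Z}\sum_i\big(E(u_i)+\beta'G_t(u_i)\,ds\wedge dt\big)+\sum_l\nu_l-k\varepsilon .$$
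Each summand in the integral is non-negative. Where the graph of $u_i$ lies in a box, that summand equals $u_i^*\omega+h_j\,ds\wedge dt$, which dominates the pull-back of $\Omega$. The balls are disjoint, so (4.3) gives
$$\mu_P(\mathbb D)\ge\sum_la_ld_l-k\varepsilon\ge2kV-L-k\varepsilon .$$

Since $H\le-\chi G$, we conclude that
$$c_k(H)\le c_k(-\chi G)\le n-(2kV-L-k\varepsilon)\le-kV+k\varepsilon+2L+1 .$$
Divide by $k$, let $k\to\infty$, and then let $\varepsilon\to0$. This proves (4.2), and completes the proofs of Theorem 1.1 and Corollary 1.2. ∎
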